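# Zero products of Toeplitz operators on the polydisc

Claude

*Autonomous unpublished manuscript*

**Abstract.** The zero-product problem asks whether a finite product of nonzero Toeplitz operators with bounded symbols must be nonzero. We show that the answer is no on both the Bergman space and the Hardy space of the polydisc, in every dimension $d\ge2$. Three factors suffice on the Bergman space, and thirteen suffice on the Hardy space. Thus the Aleman–Vukotić theorem does not extend to the polydisc. All our symbols are continuous.

## 1. Introduction

Let $\nu$ be either normalized arc length on the unit circle $\mathbb T$, or the measure $\frac{\alpha+1}{\pi}(1-|z|^2)^\alpha dA$ on the unit disc $\mathbb D$, where $\alpha>-1$. The closure of the holomorphic polynomials in $L^2(\nu^d)$ is, respectively, the Hardy space $H^2(\mathbb T^d)$ or the Bergman space $A^2_\alpha(\mathbb D^d)$. Let $P$ be the orthogonal projection onto this space. For a bounded function $f$, put $T_fu=P(fu)$. It is standard that $T_f=0$ only when $f=0$ almost everywhere.

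**Zero-product problem.** If $f_1,\dots,f_N$ are bounded and $T_{f_1}\cdots T_{f_N}=0$, must some $f_j$ vanish almost everywhere?

The problem originates in the work of Brown and Halmos [4]. See [12, 14] for recent accounts.

### Previous results

On $H^2(\mathbb T)$ the answer is yes. This was proved for $N=2$ by Brown and Halmos [4], for $N\le5$ by Guo [11], for $N\le6$ by Gu [9], and for all $N$ by Aleman and Vukotić [2]. On $H^2(\mathbb T^d)$, Ding [8] obtained a positive answer for $N=2$.

On Bergman spaces, positive answers are known for restricted classes of symbols. These include:

- two harmonic symbols on the disc (Ahern and Čučković [1]), and two pluriharmonic symbols on the polydisc (Choe, Lee, Nam and Zheng [6]);
- a limited number of symbols satisfying harmonicity and boundary regularity conditions, on the ball or polydisc (Choe, Koo and Lee [5]);
- any number of finite sums of quasihomogeneous symbols, on bounded Reinhardt domains (Čučković, Huo and Şahutoğlu [7]);
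- any number of harmonic symbols continuous on the closed ball (Wang and Zhao [14]).

Counterexamples with bounded symbols are known on the Fock space. Bauer and Le [3] found one with three factors, and Qin [12] found one with two factors in dimension at least two. To our knowledge, no counterexample with any number of factors was known on the Hardy or Bergman space of a polydisc or ball.

### New results

**Theorem A.** Let $d\ge2$, $\alpha>-1$ and $\delta>0$. There are nonzero $f,g,h\in C(\overline{\mathbb D}^d)$ with $\|g-1\|_\infty<\delta$ such that
$$T_fT_gT_h=0\quad\text{on }A^2_\alpha(\mathbb D^d).$$

**Theorem B.** Let $d\ge2$. There are nonzero $f_1,\dots,f_{13}\in C(\mathbb T^d)$ such that
$$T_{f_1}T_{f_2}\cdots T_{f_{13}}=0\quad\text{on }H^2(\mathbb T^d).$$

**Theorem C.** For $d=2$, the products constructed in Theorems A and B can be given any prescribed finite rank by replacing only the middle symbol with another continuous function.

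It suffices to prove Theorems A and B for $d=2$. Indeed, adding variables on which the symbols do not depend tensors each operator with the identity.

We do not determine the least possible number of factors. It is two or three on $A^2_\alpha(\mathbb D^d)$, and between three and thirteen on $H^2(\mathbb T^d)$. Our method does not settle the Bergman-space problem on the disc or ball.

### Method

Our construction has features in common with Gu and Zheng's study of $T_fT_g-T_{fg}$ on the bidisc [10]. They expand symbols in one variable, which turns an operator into an infinite matrix of one-variable operators. They then isolate individual coefficients by shifting them to the edge of this matrix. They also show that disjointness of supports in each variable can produce nonzero compact products.

Gu and Zheng use the edge to prove rigidity. We use a similar edge to construct examples. Write the variables as $(z,w)$. We shift each $z$-coefficient of the input to the edge $z^0$, labelling it by a frequency in $w$ so that it can still be recovered. A compact factor in $z$ then suppresses everything off the edge.

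This produces a Toeplitz product $B$ whose range consists of functions that are nearly independent of $z$. Interchanging the variables gives a second range whose functions are nearly independent of $w$. Section 2 shows that a single nonzero multiplier makes two such ranges exactly orthogonal. Sections 3 and 4 construct $B$ in the two settings.

## 2. Making two ranges orthogonal

Let $\mathcal H$ be $H^2(\mathbb T^2)$ or $A^2_\alpha(\mathbb D^2)$. Unless otherwise stated, indices are nonnegative integers. Put
$$s_j=\int|z|^{2j}\,d\nu,\qquad u[j,m]=s_j^{-1}\langle u,z^jw^m\rangle .$$
The Taylor coefficient of $z^jw^m$ in $u$ is $u[j,m]/s_m$. In the Hardy case, every $s_j$ equals $1$.

Define
$$(Uu)(z,w)=u(w,z),\qquad f^\sharp(z,w)=\overline{f(w,z)}.$$
Then $(UT_fU)^*=T_{f^\sharp}$. Parseval's identity, applied to $\langle z^nu,w^mUv\rangle$, gives
$$\langle z^n\bar w^m u,Uv\rangle=\sum_{i,j\ge0}u[j,m+i]\,\overline{v[i,n+j]}. \tag{1}$$

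Let $\mathcal W$ be the Banach algebra of functions
$$g=\sum_{m,n\ge0}g_{mn}z^n\bar w^m,\qquad \|g\|_{\mathcal W}=\sum|g_{mn}|<\infty .$$

**Lemma 1.** Let $\kappa\ge0$, and let $\Omega(m)\ge1$ be a sequence satisfying $\Omega(m+i)\le(1+i)^\kappa\Omega(m)$. Define the seminorm
$$\|u\|_\Omega=\sup_m\frac{|u[0,m]|}{\Omega(m)} .$$
Let $B$ be a bounded operator on $\mathcal H$. Suppose that every $u=Bp$, with $p$ a polynomial, satisfies
$$u[0,0]=0,\qquad |u[j,m]|\le\eta_j\,\Omega(m)\|u\|_\Omega\quad(j\ge1,\ m\ge0), \tag{2}$$
where the constants $\eta_j\geq 0$ satisfy $\eta:=\sum_{j\ge1}(1+j)^\kappa\eta_j\le1/5$.

(a) There is a nonzero $g\in\mathcal W$ with $\|g-1\|_{\mathcal W}\le4\Omega(0)^2\eta$ such that $(UBU)^*T_gB=0$.

(b) If $B$ is injective on polynomials, then for every $N\ge1$ there is $g\in\mathcal W$ such that $(UBU)^*T_gB$ has rank $N$.

*Proof.* Let $M$ be the image of the polynomials under $B$. We have
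$$\langle (UBU)^*T_gBp,q\rangle=\langle gBp,UB(Uq)\rangle,$$
so it suffices to study the form $\langle gu,Uv\rangle$ on $M\times M$.

For a finite sum $\Xi=\sum_t u_t\otimes\bar v_t\in M\otimes\overline M$, set
$$\Xi[j,m;i,n]=\sum_tu_t[j,m]\overline{v_t[i,n]},\qquad
\|\Xi\|=\sup_{m,n\ge1}\frac{|\Xi[0,m;0,n]|}{\Omega(m)\Omega(n)} .$$
By (2), allowing $m=0$ or $n=0$ does not change this supremum.

Put $\eta_0=1$, so that the inequality in (2) also holds for $j=0$. Apply it first to $\sum_t\overline{v_t[i,n]}\,u_t\in M$, and then, for each $m'$, to $\sum_t\overline{u_t[0,m']}\,v_t\in M$. This gives
$$|\Xi[j,m;i,n]|\le\eta_j\eta_i\,\Omega(m)\Omega(n)\|\Xi\|. \tag{3}$$

Let $\ell_{mn}(\Xi)=\sum_t\langle z^n\bar w^mu_t,Uv_t\rangle$. By (1),
$$\ell_{mn}(\Xi)=\sum_{i,j\ge0}\Xi[j,m+i;i,n+j].$$
Estimating the terms with $(i,j)\ne(0,0)$ by (3), we obtain
$$|\ell_{mn}(\Xi)-\Xi[0,m;0,n]|\le\theta\,\Omega(m)\Omega(n)\|\Xi\|,
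\qquad\theta=(1+\eta)^2-1<1. \tag{4}$$

Consider the array
$$L\Xi=\left(\frac{\ell_{mn}(\Xi)}{\Omega(m)\Omega(n)}\right)_{m,n\ge1}.$$
It belongs to $c_0$. Indeed, $\int z^n\bar w^mF\,d\nu^2\to0$ as $m+n\to\infty$ for every $F\in L^1(\nu^2)$, by density of the polynomials in $z,\bar z,w,\bar w$. By (4),
$$\|L\Xi\|_\infty\ge(1-\theta)\|\Xi\|.$$
The Hahn–Banach theorem and the duality $c_0^*=\ell^1$ now show that every linear functional $\lambda$ with $|\lambda(\Xi)|\le C\|\Xi\|$ can be written as
$$\lambda=\sum_{m,n\ge1}g_{mn}\ell_{mn},\qquad\sum|g_{mn}|\le\frac C{1-\theta}. \tag{5}$$
Here we have used $\Omega\ge1$.

For (a), take $\lambda=-\ell_{00}$. Since $\Xi[0,0;0,0]=0$, inequality (4) allows $C=\theta\,\Omega(0)^2$. The nonzero function
$$g=1+\sum_{m,n\ge1}g_{mn}z^n\bar w^m$$
satisfies $\langle gu,Uv\rangle=0$ on $M\times M$. The norm bound follows from $\theta/(1-\theta)\le4\eta$.

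For (b), the space $M$ is infinite-dimensional. By (2), the functionals $u\mapsto u[0,m]$ separate its points. Choose $N$ of them that are linearly independent on $M$, with indices $m_1,\dots,m_N$. Apply (5) to $\lambda(\Xi)=\sum_{k=1}^N\Xi[0,m_k;0,m_k]$, and put $g=\sum_{m,n\ge1} g_{mn}z^n\bar w^m$. The resulting form has rank $N$. ∎

## 3. The Bergman space

Here $B$ will be a single Toeplitz operator. We use Lemma 1 with $\Omega\equiv1$ and $\kappa=0$. Fix $\tau=2\alpha+5>3$.

### The symbol

Order the set $J=\{(n,c):n\ge8c\}$ lexicographically, first by $n$ and then by $c$. In this order, partition the positive integers into consecutive intervals
$$I_{n,c}=[L_{n,c},\,L_{n,c}+2^{n+2}),\qquad(n,c)\in J .$$
Then
$$1\le L_{n,c}\le\sum_{k\le n}(k/8+1)2^{k+2}\le(n+8)2^n . \tag{6}$$

The annulus
$$A_n=\{w:\tau2^{-n}<-\log|w|^2<(\tau+1)2^{-n}\}$$
has $\nu$-measure comparable to $2^{-n(\alpha+1)}$. We can therefore choose continuous radial functions $b_n$, supported in $A_n$, with
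$$0\le b_n\le C2^{n(\alpha+1)},\qquad\int b_n\,d\nu=1 .$$

Let $0<r<1/2$, to be chosen small. Let $\rho\ge0$ be continuous and radial, supported in $r<|z|<2r$, with $\int\rho\,d\nu=1$. Define
$$h(z,w)=\rho(z)\sum_{(n,c)\in J}\Big(\frac rz\Big)^c e^{-\tau n}\,b_n(w)\,\bar w^{-L_{n,c}} . \tag{7}$$
Each term is extended by zero outside the support of $\rho(z)b_n(w)$, and is continuous. By (6), its modulus is at most
$$C'\|\rho\|_\infty\exp\Big(-\tau n+(\alpha+1)n+\frac{(\tau+1)n}2\Big)=C'\|\rho\|_\infty e^{-n}.$$
There are at most $n+1$ terms for each $n$. Hence $h\in C(\overline{\mathbb D}^2)$.

### The action of $T_h$

Put
$$\mu_n(a)=e^{-\tau n}\int b_n(w)|w|^{2a}\,d\nu,\qquad E_n(a)=e^{-\tau(n+a2^{-n})}.$$
The definition of $A_n$ gives
$$e^{-a2^{-n}}E_n(a)\le\mu_n(a)\le E_n(a). \tag{8}$$
We also have
$$\frac{E_n(a)}{E_{n+1}(a)}=e^{\tau(1-a2^{-n-1})}. \tag{9}$$

Write a polynomial as $p=\sum_{c,a}r^{-c}x_{c,a}z^cw^a$, and let $u=T_hp$. Integration in polar coordinates gives
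$$u[j,m]=t_jV_j(m), \tag{10}$$
where
$$t_j=\frac1{s_jr^j}\int\rho(z)|z|^{2j}\,d\nu,\qquad
V_j(m)=\sum_{\substack{(n,c)\in J\\L_{n,c}\le m}}\mu_n(m-L_{n,c})\,x_{c+j,\;m-L_{n,c}} .$$
In particular, $u[0,0]=0$. Moreover $t_0=1$, and Jensen's inequality $s_j\ge s_1^j$ gives $t_j\le(4r/s_1)^j$.

Define
$$W_c(a)=\max_{n\ge8c}E_n(a),\qquad\|x\|=\max_{c,a}W_c(a)|x_{c,a}| .$$

**Lemma 2.** For all $j$ and $m$, we have $|V_j(m)|\le2e^{8\tau j}\|x\|$. Moreover, $\sup_m|V_0(m)|\ge\|x\|/14$.

*Proof.* Since $E_{n+8j}(a)\ge e^{-8\tau j}E_n(a)$, we have $W_{c+j}(a)\ge e^{-8\tau j}W_c(a)$. Therefore
$$W_c(a)|x_{c+j,a}|\le e^{8\tau j}\|x\|. \tag{11}$$

Let $m\in I_{n,c}$. The sum defining $V_j(m)$ runs over $(n,c)$ and its predecessors in $J$. By (8) and (11), the term indexed by $(n,c)$ has modulus at most $e^{8\tau j}\|x\|$.

Let $(n',c')$ lie $i\ge1$ places before $(n,c)$, and put $a'=m-L_{n',c'}$. The interval lengths are nondecreasing, so $a'\ge i2^{n'+2}$. By (8) and (9),
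$$\frac{\mu_{n'}(a')}{W_{c'}(a')}\le\frac{E_{n'}(a')}{E_{n'+1}(a')}\le e^{\tau(1-2i)}\le e^{-\tau i}.$$
Thus all predecessors together contribute at most
$$\frac{e^{8\tau j}\|x\|}{e^\tau-1}\le\frac{e^{8\tau j}\|x\|}{19}. \tag{12}$$
This proves the first assertion.

For the second, choose $(c,a)$ attaining $\|x\|$, and choose $n\ge8c$ with $E_n(a)=W_c(a)$. Since $E_n(a)\ge E_{n+1}(a)$, equation (9) gives $a\le2^{n+1}$. Hence $m=L_{n,c}+a$ belongs to $I_{n,c}$, and (8) gives $\mu_n(a)\ge e^{-2}W_c(a)$. By (12),
$$|V_0(m)|\ge\Big(e^{-2}-\frac1{19}\Big)\|x\|\ge\frac{\|x\|}{14}.\qquad∎$$

### Proof of Theorem A

By (10) and Lemma 2, $\|u\|_\Omega\ge\|x\|/14$. So $T_h$ is injective on polynomials, and in particular $h\ne0$. Furthermore, (2) holds with
$$\eta_j=28\left(\frac{4re^{8\tau}}{s_1}\right)^j .$$
The sum $\sum_{j\ge1}\eta_j$ tends to zero as $r\to0$. For small $r$, Lemma 1(a) gives a nonzero $g\in\mathcal W$ with $\|g-1\|_\infty<\delta$ and
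$$T_{h^\sharp}T_gT_h=0 .$$
This proves Theorem A. Lemma 1(b) gives the Bergman part of Theorem C. ∎

## 4. The Hardy space

The Hardy space has no nonzero compact Toeplitz operators and no radial cutoffs. We replace $\rho$ by a product containing two disjointly supported symbols. In place of the functions $b_n$, we impose an exact linear relation that controls overlaps between the frequency labels.

We repeatedly use the identity
$$T_{\bar F}T_fT_G=T_{\bar FfG}\qquad(F,G\in H^\infty). \tag{13}$$

### 4.1. A Toeplitz product close to a rank-one projection

In this subsection, operators act on $H^2(\mathbb T)$. Let $S=T_z$, and let $\Pi=I-SS^*$ be the projection onto the constants. For an operator $R$, write $R_{jn}=\langle Rz^n,z^j\rangle$.

We use the Gevrey class $\mathcal G$ of order two on $\mathbb T$ or $\mathbb T^2$. It consists of the smooth functions whose derivatives of each order $k$ are bounded by $C^{k+1}(k!)^2$, for some $C$. We need the following standard facts (see [13] for background).

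- Membership in $\mathcal G$ is local, and real-analytic functions belong to $\mathcal G$.
- The class is an algebra and contains the reciprocal of each zero-free member.
- It contains nonzero nonnegative functions with arbitrarily small support.
- A continuous function belongs to $\mathcal G$ exactly when its Fourier coefficients are $O(e^{-c\sqrt{|n|}})$ for some $c>0$.

**Lemma 3.** There are a bounded operator $R$ and constants $C,c_0>0$ with
$$|R_{jn}|\le Ce^{-c_0(\sqrt j+\sqrt n)} \tag{14}$$
such that, for every sufficiently small $\varepsilon>0$, the operator $K=\Pi+\varepsilon R$ is injective and has a factorization
$$K=T_aT_\xi T_\phi T_{\bar\beta}. \tag{15}$$
Here $\xi,\phi$ are nonzero continuous functions on $\mathbb T$. The functions $a,\beta$ belong to the disc algebra and have no zeros in $\overline{\mathbb D}$.

*Proof.* Fix nonzero nonnegative $\chi,\psi\in\mathcal G$ with disjoint supports, such that $\psi$ attains its maximum at $1$. Then $\psi(1)>\hat\psi(0)>0$. Put
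$$\chi_+=P\chi,\qquad\psi_+=P\psi,\qquad\psi_-=\psi-\psi_+ .$$
On $\mathbb T$ we have $2\operatorname{Re}\chi_+=\chi+\hat\chi(0)>0$. Thus $\chi_+$ has positive real part on $\overline{\mathbb D}$, and the same holds for $\psi_+$. Define
$$a=1/\chi_+\in\mathcal G,\qquad R=T_aT_\chi T_\psi S^* .$$

Because the supports are disjoint, $\chi(z)\psi(\zeta)/(1-z\bar\zeta)$ belongs to $\mathcal G$ on $\mathbb T^2$. The Cauchy formula gives
$$(T_\chi T_\psi)_{jn}=\iint\frac{\chi(z)\psi(\zeta)}{1-z\bar\zeta}\,\zeta^n\bar z^j\,d\nu(\zeta)\,d\nu(z).$$
By the Fourier characterization, $\sum_{j,n\ge0}(T_\chi T_\psi)_{jn}z^j\bar\zeta^n$ belongs to $\mathcal G$. Multiplying it by $a(z)\bar\zeta$ gives $\sum R_{jn}z^j\bar\zeta^n$. This proves (14).

Next put
$$b=1-z+\varepsilon\psi_+,\qquad\beta=1-z+\varepsilon z\big(\psi_+-\hat\psi(0)\big).$$
The function $b$ has positive real part on $\overline{\mathbb D}$. At $z=1$, the real part of $z(\psi_+-\hat\psi(0))$ is $(\psi(1)-\hat\psi(0))/2>0$. Hence $\operatorname{Re}\beta>0$ on a neighbourhood of $1$ in $\overline{\mathbb D}$ that does not depend on $\varepsilon$. Outside that neighbourhood, $|1-z|$ is bounded below. So $\beta$ is zero-free on $\overline{\mathbb D}$ for small $\varepsilon$.

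On $\mathbb T$ we have $\bar\beta=1-\bar z+\varepsilon\bar z\psi_-$. Define
$$\xi=\chi b,\qquad\phi=\frac1b+\frac{\bar z}{\bar\beta}=\frac{\varepsilon\bar z\psi}{b\bar\beta}.$$
Using the first expression for $\phi$ and (13), we compute
$$\begin{aligned}
T_bT_\phi T_{\bar\beta}&=T_{\bar\beta}+T_bS^*\\
&=(I-S^*+\varepsilon T_{\psi_-}S^*)+(S^*-SS^*+\varepsilon T_{\psi_+}S^*)\\
&=\Pi+\varepsilon T_\psi S^* .
\end{aligned}$$
Multiply on the left by $T_aT_\chi$. Since $T_\chi T_b=T_\xi$ and $T_aT_\chi1=1$, we obtain (15).

Finally, $T_a$ and $T_{\bar\beta}$ are invertible. If $T_\phi q=0$, then $\overline{\phi q}$ is an $H^2$ function vanishing on an arc, so $\phi q=0$. Hence $q$ vanishes on a set of positive measure, and $q=0$. The same argument applies to $T_\xi$. Thus $K$ is injective. ∎

### 4.2. Weights

Put
$$\Lambda=\bigcup_{c\ge0}[4^c,\,4^c+c],\qquad\Omega(m)=\big(1+\operatorname{dist}(m,\Lambda)\big)^{20}.$$
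Then $\Omega(m+i)\le(1+i)^{20}\Omega(m)$. Since $4^{c+1}-4^c>3c$, we also have
$$\Omega(4^c+k)=\big(1+\max(k-c,0)\big)^{20}\qquad(0\le k\le2c). \tag{16}$$

**Lemma 4.** There is a nondecreasing sequence $(\gamma_k)$ with $\gamma_0=1$ and $\log\gamma_k=O(k^{1/3})$ such that
$$\frac{\gamma_{k-1}}{\gamma_k}(k+1)^5\le\frac14\,\Omega(4^c+k)\qquad\text{whenever }k>2c. \tag{17}$$

*Proof.* Call $k\ge1$ *exceptional* if $\Omega(4^c+k)<4(k+1)^5$ for some $c<k/2$. Put $\gamma_k=4(k+1)^5\gamma_{k-1}$ for exceptional $k$, and $\gamma_k=\gamma_{k-1}$ otherwise. Then (17) holds.

To estimate the growth, let $k\le N$ be exceptional, with $c$ as in the definition. Then $4^c+k$ lies within $D=2(N+1)^{1/4}$ of some interval $[4^e,4^e+e]$.

If $e\le c$, then $k/2<k-c\le D$, which leaves at most $2D$ values of $k$.

If $e>c$, then $\frac34\,4^e\le4^e-4^c\le N+D$. Hence $c<e=O(\log N)$. For each such pair $(c,e)$, the integer $k$ lies in a fixed interval of length $e+2D$.

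There are therefore $O(N^{1/4}\log^2N)$ exceptional integers up to $N$. Consequently,
$$\log\gamma_N=O(N^{1/4}\log^3N)=O(N^{1/3}).\qquad∎$$

### 4.3. The operator $B$

We return to $H^2(\mathbb T^2)$. A subscript $z$ or $w$ indicates the variable in which a one-variable operator acts.

Let $K=\Pi+\varepsilon R$ be as in Lemma 3, and put $d_k=k(k+1)/2$. Define
$$y=\sum_{k,n\ge0}\gamma_kK_{kn}\,z^{d_k}\bar w^n
=1+\varepsilon\sum_{k,n\ge0}\gamma_kR_{kn}\,z^{d_k}\bar w^n .$$
By (14) and Lemma 4, the last series converges absolutely in $\mathcal W$. Its sum does not depend on $\varepsilon$. Thus $y$ is invertible in $\mathcal W$ for small $\varepsilon$. Put
$$\sigma=\sum_{c\ge0}\frac{\bar z^c\,w^{4^c}}{(c+1)^2},\qquad B=K_z\,T_\sigma\,K_w\,T_{w/y}. \tag{18}$$

For a polynomial $p$, write
$$q=T_{w/y}\,p,\qquad v=K_wq,\qquad V=T_\sigma v,\qquad u=K_zV=Bp .$$
We measure $v$ by the finite quantity
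$$\|v\|_*=\sup_{c\ge0,\ 0\le k\le2c}\ \frac{|v[c,k]|}{(c+1)^2\,\Omega(4^c+k)} .$$
The choice of $y$ ensures that this quantity controls the other coefficients of $v$ as well.

**Lemma 5.** If $k\ge1$ and $0\le c\le k$, then
$$|v[c,k]|\le\frac{\gamma_{k-1}}{\gamma_k}(k+1)^5\|v\|_* .$$

*Proof.* We have $T_{z^n\bar w^m}=S_z^nS_w^{*m}$, and $S_z$ commutes with $S_w^*$. Hence $g\mapsto T_g$ is multiplicative on $\mathcal W$. It follows that
$$T_yq=T_yT_{1/y}S_wp=wp . \tag{19}$$

Write $q=\sum_nq_n(z)w^n$ and $v=\sum_kv_k(z)w^k$, so that $v_k=\sum_nK_{kn}q_n$. Taking the coefficient of $w^0$ in (19) gives
$$0=\sum_{k,n}\gamma_kK_{kn}z^{d_k}q_n(z)=\sum_k\gamma_kz^{d_k}v_k(z).$$
These series converge absolutely in $H^2(\mathbb T)$.

For $c\le k$ we have $d_k\le d_k+c<d_{k+1}$. Taking the coefficient of $z^{d_k+c}$ therefore gives
$$\gamma_k\,v[c,k]=-\sum_{l<k}\gamma_l\,v[c+d_k-d_l,\;l]. \tag{20}$$
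For $l<k$, the index $c'=c+d_k-d_l$ satisfies
$$l<k\le c',\qquad c'+1\le d_{k+1}\le(k+1)^2 .$$
Thus $\Omega(4^{c'}+l)=1$, and $|v[c',l]|\le(k+1)^4\|v\|_*$. The sum in (20) has $k$ terms, each with $\gamma_l\le\gamma_{k-1}$. The lemma follows. ∎

**Lemma 6.** For all $n$ and $m$,
$$|V[n,m]|\le2(n+1)^3\,\Omega(m)\|v\|_* .$$
Moreover, $\|V\|_\Omega\ge\frac12\|v\|_*$.

*Proof.* By the definition of $\sigma$,
$$V[n,m]=\sum_{c:\,4^c\le m}\frac{v[c+n,\;m-4^c]}{(c+1)^2}. \tag{21}$$
Fix $n,m$. For an index $c$ in this sum, write $k=m-4^c$. Call $c$ *near* if $k\le\max(2c,c+n)$, and *far* otherwise.

For a far index, Lemma 5 and (17) give
$$|v[c+n,k]|\le\tfrac14\Omega(m)\|v\|_* .$$
Since $\sum_c(c+1)^{-2}<2$, all far terms together contribute at most $\frac12\Omega(m)\|v\|_*$.

For a near index, we have $k\le2(c+n)$ and
$$\Omega(4^{c+n}+k)\le\Omega(m).$$
Indeed, the left side equals $1$ if $k\le c+n$, while for $k\le2c$ the inequality follows from (16). Hence each near term has modulus at most
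$$\frac{(c+n+1)^2}{(c+1)^2}\,\Omega(m)\|v\|_*\le(n+1)^2\,\Omega(m)\|v\|_* .$$

There are at most $n+1$ near indices. To see this, consider the distinct integers $m-4^c-2c$. For a near index, this integer is at most $n$. Unless $c$ is the largest index in (21), it is at least $4^{c+1}-4^c-2c\ge1$. This proves the count, and the first assertion follows.

Now take $n=0$ and $m=4^c+k$, where $0\le k\le2c$. Then $c$ is the only near index, so
$$\frac{|V[0,m]|}{\Omega(m)}\ge\frac{|v[c,k]|}{(c+1)^2\,\Omega(4^c+k)}-\frac12\|v\|_* .$$
Taking the supremum over these $(c,k)$ proves the second assertion. ∎

### 4.4. Proof of Theorem B

Since $u=K_zV$,
$$u[j,m]=\delta_{j0}V[0,m]+\varepsilon\sum_nR_{jn}V[n,m]. \tag{22}$$
By (21), $V[n,0]=0$ for all $n$. Hence $u[0,0]=0$.

Put
$$r_j=2\sum_n|R_{jn}|(n+1)^3 .$$
These numbers do not depend on $\varepsilon$, and (14) gives $\sum_j(1+j)^{20}r_j<\infty$. If $\varepsilon r_0\le1/4$, Lemma 6 and (22) give
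$$\|u\|_\Omega\ge\tfrac14\|v\|_*,\qquad
|u[j,m]|\le4\varepsilon r_j\,\Omega(m)\|u\|_\Omega\quad(j\ge1). \tag{23}$$
Thus, for sufficiently small $\varepsilon$, Lemma 1 applies with $\kappa=20$ and $\eta_j=4\varepsilon r_j$. It gives a nonzero $g\in\mathcal W$ such that
$$(UBU)^*T_gB=0 .$$

It remains to count the factors. By (13), (15) and (18),
$$B=T_{a(z)}T_{h_1}T_{h_2}\cdots T_{h_6},$$
where
$$\begin{aligned}
h_1&=\xi(z),&h_2&=\phi(z),&h_3&=\overline{\beta(z)}\,\sigma(z,w)\,a(w),\\
h_4&=\xi(w),&h_5&=\phi(w),&h_6&=\overline{\beta(w)}\,w/y(z,w).
\end{aligned}$$
Put $G=\overline{a(w)}\,g\,a(z)$. One more application of (13) gives
$$T_{h_6^\sharp}\cdots T_{h_1^\sharp}\;T_G\;T_{h_1}\cdots T_{h_6}=0 .$$
All thirteen symbols are continuous. They are nonzero because $\xi,\phi,\sigma,g$ are nonzero and $a,\beta,y$ are zero-free. This proves Theorem B. ∎

### 4.5. Completion of the proof of Theorem C

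Suppose $Bp=0$. By (23), $\|v\|_*=0$, so $v[c,k]=0$ for $k\le2c$. Lemma 5 then gives $v=0$. Since $K$ is injective, $q=0$, and (19) gives $p=0$.

Thus $B$ is injective on polynomials, and Lemma 1(b) applies. It changes only $g$, and therefore only the middle symbol $G$. This proves the Hardy part of Theorem C. ∎
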